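\documentclass{amsart}

\usepackage{amssymb,enumerate,url}

\title{Determinacy from Large Cardinals for Ordinal and Class Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rst}{{\upharpoonright}}
\newcommand{\ON}{\operatorname{ON}}
\newcommand{\Coll}{\operatorname{Coll}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\Pc}{\mathcal{P}_{\omega_1}}
\newcommand{\Ch}{\mathsf{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
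\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\NBG}{\mathsf{NBG}}
\newcommand{\MK}{\mathsf{MK}}
\newcommand{\AD}{\mathsf{AD}}

\begin{document}

\begin{abstract}
Assuming a proper class of Woodin limits of Woodin cardinals, we prove the determinacy of every game of length $\om$ on an ordinal whose payoff set belongs to the Chang model $L(\ON^\om)$, or to its extension by the club filters. These payoff sets and all their continuous preimages are homogeneously Suslin. In $\NBG$ with $\Pi^1_1$ reflection, the same large cardinals yield determinacy for every proper class game definable in the Chang model. This is the analogue for class games of the Martin--Steel--Woodin theorem on $L(\R)$, and it extends Woodin's determinacy theorem for the Chang model from integer moves to arbitrary ordinal moves. We also obtain a perfect set theorem at every strong limit cardinal of countable cofinality.
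\end{abstract}

\maketitle

\section{Introduction}

The theory of games on $\om$ has two layers. Borel games are determined in $\ZFC$, and the interest there lies in how much of $\ZFC$ each level of the hierarchy requires \cite{Fr,Ma75}. Past the Borel sets large cardinals take over, and by the work of Martin, Steel and Woodin they give determinacy for every payoff set in $L(\R)$. For games with a proper class of moves, the first layer has been explored in some detail. Gitman and Hamkins \cite{GH} identified clopen determinacy with elementary transfinite recursion. Hachtman \cite{Ha} showed that open determinacy is strictly stronger, and that Morse--Kelley set theory, $\MK$, does not prove Borel determinacy for class games. Sato \cite{Sa} separated the clopen and open principles in consistency strength. At the other extreme, some first-order definable class games are not determined \cite{GH}. It is natural to ask whether class games have a second layer, in which large cardinals settle the games defined by quantifying over plays.

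Our main result is that they do. When the moves are ordinals, the plays are $\om$-sequences of ordinals, so the role of $L(\R)$ falls to the Chang model $\Ch=L(\ON^\om)$. We prove (Theorem~\ref{thm:main}) that \emph{if there is a proper class of Woodin limits of Woodin cardinals, then for every ordinal $\lambda$, every game on $\lambda$ with payoff set in $\Ch$ is determined.} The same holds for the larger model $\Ch^+$ obtained by adding the club filters, and for all continuous preimages of these payoff sets, on any set of moves. In fact all these sets are homogeneously Suslin. The version for proper class games follows by reflection (Theorem~\ref{thm:class}).

The closest earlier result is Woodin's theorem \cite{Wo}, from the same hypothesis, that $\Ch$ and $\Ch^+$ satisfy $\AD^+$ and that $\om_1$ is supercompact in $\Ch^+$. We follow the account of it by Gappo and Sargsyan \cite{GS}, who derive $\AD^+$ in $\Ch$ from a hypothesis on hod mice. Woodin's theorem finds strategies inside the model. This is impossible for ordinal moves, since $\ZF$ refutes the determinacy of all games on $\om_1$ \cite{My}; our strategies lie in $V$. For ordinals that are ranks in a definable prewellorder of the reals, one can pass to a game on real codes, as Harrington and Kechris did \cite{HK}, and appeal to the determinacy of long games \cite{Ne}. For general $\lambda$ there are no such codes. The Martin--Steel theorem \cite{MS} allows any set of moves, but it handles only quantifiers over the reals, and its analogue for quantifiers over $\lambda^\om$ is false (Remark~\ref{rem:limits}). Taranovsky \cite{Ta} has considered the determinacy of definable games on all ordinals as a candidate axiom. To our knowledge, no proof from large cardinals was known even for payoff sets in $\Ch$.

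The proof uses Woodin's stationary tower. The difficulty is that a generic embedding moves ordinals in a way that depends on the generic. We deal with this by replacing each play, continuously, with a \emph{description} that carries conditions deciding where the relevant ordinals go. Once descriptions are available, we can adapt Woodin's methods for producing trees and measures \cite[Chapter 3]{La}, \cite{St}. In the final section we draw consequences for longer games and for perfect sets in $\lambda^\om$, and indicate the limits of the theorem.

The prerequisites are forcing and the basic theory of the stationary tower. We quote the results that we need, and use neither inner model theory nor Woodin's theorem on $\Ch^+$.

\section{Background and definitions}

We work in $\ZFC$, except in \S\ref{sec:class}. A subset of $\Pc(X)$ is \emph{club} if it includes the collection of countable sets closed under some function $X^{<\om}\to X$, and is \emph{stationary} if it meets every club. For an $\om$-sequence $z$, we write $z^0$ and $z^1$ for its even and odd parts.

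\subsection{Games and homogeneous sets}

We give $E^\om$ the product of the discrete topologies. In the game $G(B)$, for $B\subseteq E^\om$, Players I and II alternate moves from $E$, and I wins if the resulting sequence is in $B$. If $T$ is a tree on $E\times Z$ and $s\in E^n$, then $T_s=\{u\in Z^n\mid (s,u)\in T\}$.

A \emph{measure} is a countably complete ultrafilter, possibly principal. A \emph{tower} on $Z$ is a sequence $\la\nu_n\ra$, where $\nu_n$ is a measure on $Z^n$ and $\nu_{n+1}$ projects to $\nu_n$ under restriction. We ignore the trivial measure $\nu_0$. The tower is \emph{wellfounded} if whenever $X_n\in\nu_n$ for all $n$, some $w\in Z^\om$ has $w\rst n\in X_n$ for all $n$. A set $B\subseteq E^\om$ is \emph{$\kappa$-homogeneous} if there are $\kappa$-complete measures $\la\nu_s\mid s\in E^{<\om}\ra$ such that each $\la\nu_{x\rst n}\ra$ is a tower, and this tower is wellfounded exactly when $x\in B$.

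\begin{Theorem}[Martin; Martin--Steel]\label{thm:MS} Let $E$ be an infinite set.
\begin{enumerate}
\item If $B\subseteq E^\om$ is $|E|^+$-homogeneous, then $G(B)$ is determined.
\item If $\delta$ is Woodin, $E\in V_\delta$, and $R\subseteq(E\times\om)^\om$ is $\delta^+$-homogeneous, then $\{x\mid(\forall r\in\om^\om)\,(x,r)\notin R\}$ is $\kappa$-homogeneous for every $\kappa<\delta$.
\end{enumerate}
\end{Theorem}

See \cite{MS}, and \cite{St,MaBook} for treatments with an arbitrary set of moves. The next lemma is a piece of bookkeeping.

\begin{Lemma}\label{lem:pad} Let $\kappa$ be measurable. Suppose each $x\in E^\om$ is assigned a sequence $\la(\nu^x_n,Y^x_n)\ra_{n\geq1}$, where $\nu^x_n$ is a $\kappa$-complete measure on a finite power of $V_\kappa$, and each term is determined by a finite initial segment of $x$. Then the set of $x$ such that $\la\nu^x_n\ra$ is a wellfounded tower with $Y^x_n\in\nu^x_n$ for all $n$ is $\kappa$-homogeneous.
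\end{Lemma}

\begin{proof} Fix an illfounded tower of $\kappa$-complete measures, for instance the powers of a measure on $\kappa$ arranged to concentrate on decreasing sequences. We define the system by recursion on $s$. Suppose the first $n$ pairs have been used. If $s$ does not yet determine the next pair $(\nu_{n+1},Y_{n+1})$, append a dummy coordinate concentrating on $0$. If it does, check whether $\nu_{n+1}$ is a measure on $(V_\kappa)^{n+1}$ that projects to $\nu_n$ and contains $Y_{n+1}$. If so, use $\nu_{n+1}$, keeping the dummy coordinates in their places. If not, continue from then on by taking products of the current measure with the terms of the fixed illfounded tower. Along any $x$ we obtain an illfounded tower if some check fails, and otherwise we obtain $\la\nu^x_n\ra$ with dummy coordinates inserted.
\end{proof}

\subsection{The Chang model and its club filters}\label{sec:chang}

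For infinite $\lambda$, let $\mu_\lambda$ be the club filter on $\Pc(\lambda^\om)$. Put
\[
\Ch=\bigcup_\lambda L(\lambda^\om),\qquad \Ch^+=\bigcup_\lambda L(\lambda^\om)[\mu_\lambda].
\]
For $\lambda'\leq\lambda$, the filter $\mu_{\lambda'}$ is the projection of $\mu_\lambda$. So the second union is increasing, and $\Ch^+$ is the model constructed from $\ON^\om$ with all the club filters as predicates.

For any predicate $\mu$ we define structures $\A_\zeta(\lambda,\mu)=(N_\zeta,{\in},\mu\cap N_\zeta)$. Here $N_0$ is the transitive closure of $\{\lambda^\om\}$, the set $N_{\zeta+1}$ consists of the subsets of $N_\zeta$ definable with parameters over $\A_\zeta$, and we take unions at limits. By induction, each element of $N_\zeta$ has a \emph{code} consisting of finitely many formulas, finitely many ordinals, and one member of $\lambda^\om$. What the code denotes depends only on $\lambda^\om$ and the structures $\A_\xi$ for $\xi<\zeta$. Likewise, each set in $L(\A_\zeta)$ is definable over some $L_\vartheta(\A_\zeta)$ from $\A_\zeta$, finitely many ordinals, and one member of $\lambda^\om$.

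\begin{Definition} A set $B\subseteq E^\om$ is a \emph{Chang set} if $B=\pi^{-1}(A)$ for some ordinal $\lambda$, some $A\subseteq\lambda^\om$ in $\Ch^+$, and some continuous $\pi:E^\om\to\lambda^\om$.
\end{Definition}

No definability is required of $E$ or $\pi$. Every Borel subset of $E^\om$ is a Chang set, since it is generated by countably many clopen sets and $\pi(x)$ can list those that contain $x$. Games with rules are also covered, since $\pi$ can report whether each position is legal.

\subsection{The countable stationary tower}

From now on $\delta$ denotes a Woodin cardinal that is a limit of Woodin cardinals, and $\theta=(2^\delta)^+$. The tower $\Q=\Q_{<\delta}$ consists of the $a\in V_\delta$ that are stationary subsets of $\Pc(\bigcup a)$. We have $a\leq b$ when $\bigcup b\subseteq\bigcup a$ and $\sigma\cap\bigcup b\in b$ for all $\sigma\in a$.

A countable set $X$ \emph{captures} $D\subseteq\Q$ if $X\cap\bigcup a\in a$ for some $a\in D\cap X$. For inaccessible $\beta<\delta$, we call $D\subseteq\Q\cap V_\beta$ \emph{semiproper at $\beta$} if the following holds: whenever $X\prec H_\theta$ is countable, $\beta,D\in X$ and $\alpha\in X\cap\beta$, there is a countable $X'\prec H_\theta$ that includes $X$, captures $D$, and satisfies $X'\cap V_\alpha=X\cap V_\alpha$. This is a standard consequence of the usual notion of semiproperness, and is all that we use of it.

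The following facts hold at every Woodin cardinal; see \cite[\S\S2.5, 2.7]{La}.

\begin{Theorem}[Woodin]\label{thm:tower}\leavevmode
\begin{enumerate}
\item A generic $G\subseteq\Q$ yields an elementary $j:V\to M$, where $M$ is transitive and closed under $\om$-sequences in $V[G]$, and $j(\om_1)=\delta$. For $X\in V_\delta$, the set $j[X]$ is countable in $M$. For $a\in\Q$, we have $a\in G$ iff $j[\bigcup a]\in j(a)$. Every element of $M$ has the form $j(f)(j[V_\alpha])$, where $\alpha<\delta$ and $f\in V$ is a function on $\Pc(V_\alpha)$.
\item For every sequence $\vec D=\la D_\xi\mid\xi<\delta\ra$ of dense subsets of $\Q$, there is an inaccessible $\beta<\delta$ such that $D_\xi\cap V_\beta$ is semiproper at $\beta$ for all $\xi<\beta$.
\item If $\gamma<\delta$ is Woodin, then every condition in $\Q_{<\gamma}$ has an extension in $\Q$ forcing that $G\cap V_\gamma$ is $V$-generic for $\Q_{<\gamma}$.
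\end{enumerate}
\end{Theorem}

The letters $G$, $j$, $M$ will always be related as in (1). Note that $\delta=\om_1^{V[G]}$. If $\lambda<\delta$, then $j(\lambda)<(\delta^+)^V$, since the ordinals below $j(\lambda)$ are represented by functions in $V_\delta$, and $|\Q|=\delta$.

Write $G_\gamma=G\cap V_\gamma$, and let $\Gamma$ be the set of $V$-Woodin $\gamma<\delta$ for which $G_\gamma$ is $V$-generic for $\Q_{<\gamma}$. By (3), $\Gamma$ is unbounded in $\delta$. We call $g\in V[G]$ \emph{small} if it is $V$-generic for a poset in $V_\delta$.

\begin{Lemma}\label{lem:small} Every $\om$-sequence of elements of $V$ that lies in $V[G]$ belongs to $V[G_\gamma]$ for some $\gamma\in\Gamma$. So does every small $g$.
\end{Lemma}

\begin{proof} Fix a name for the sequence, and for each $n$ choose $a_n\in G$ deciding its $n$th term. As $\delta$ is regular in $V[G]$, all the $a_n$ lie in one $G_\gamma$ with $\gamma\in\Gamma$. The sequence can be computed from $G_\gamma$ and the ground model forcing relation. A small $g$ is the range of such a sequence.
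\end{proof}

Let $R(\vec D)$ be the set of all $\beta$ as in Theorem~\ref{thm:tower}(2), and let $\W$ be the family of subsets of $\delta$ that include some $R(\vec D)$. This family contains every club $C$, as we see by letting $D_\xi$ consist of the conditions of rank greater than $\min(C\setminus\xi)$. Interleaving sequences now shows that $\W$ is a proper $\delta$-complete filter.

\begin{Lemma}\label{lem:stat} Suppose $g$ is small, and $S\subseteq\delta$ belongs to $V[g]$ and meets every member of $\W$. Then $S$ is stationary in $V[G]$.
\end{Lemma}

\begin{proof} Fix a name $\dot S$ for $S$. Then $S$ is the union of the ground model sets $S_r=\{\beta\mid r\Vdash\beta\in\dot S\}$ for $r\in g$. By $\delta$-completeness, a single member of $\W$ misses all those $S_r$ that miss any member of $\W$. So for some $r\in g$, the set $S_r$ meets every member of $\W$. We may therefore assume $S\in V$.

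Let $q\in\Q$, let $\dot C$ be a name for a club in $\delta$, and let $D_\xi$ be the set of conditions deciding $\min(\dot C\setminus\xi)$. Choose $\beta\in S\cap R(\vec D)$ such that $q\in V_\beta$ and, for $\xi<\beta$, each member of $D_\xi\cap V_\beta$ decides a value below $\beta$. Let $b$ be the set of countable $\sigma\subseteq V_\beta$ such that $\sigma\cap\bigcup q\in q$ and $\sigma$ captures $D_\xi\cap V_\beta$ for all $\xi\in\sigma\cap\beta$.

This set is stationary. Given $h:V_\beta^{<\om}\to V_\beta$, start with a countable $X\prec H_\theta$ containing $h,\beta,q,\vec D$, with $X\cap\bigcup q\in q$. Extend it $\om$ times by semiproperness, so as to capture $D_\xi\cap V_\beta$ for each $\xi<\beta$ that ever appears. At each step, preserve the intersection with a $V_\alpha$ containing $q$ and the conditions used at earlier steps. The union, intersected with $V_\beta$, is in $b$ and is closed under $h$.

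Now $b\leq q$. If $b\in G$, then $j[V_\beta]\in j(b)$, so $G$ meets $D_\xi\cap V_\beta$ for every $\xi<\beta$. Hence $b$ forces $\beta\in\dot C$.
\end{proof}

\section{Homogeneity for invariant sets}\label{sec:inv}

We first isolate the property of a payoff set that the argument uses.

\begin{Definition}\label{def:inv} A set $A\subseteq\ON^\om$ with $A\in V_\delta$ is \emph{$\delta$-invariant} if there are $p\in\ON^\om\cap V_\delta$ and a formula $\Psi$, with parameters in $V$, such that the following holds for every generic $G\subseteq\Q$. Whenever $g\in V[G]$ is small, $j(p)\in V[g]$, and $y\in\ON^\om\cap V[g]$,
\[
y\in j(A)\iff V[g]\models\Psi(j(p),y).
\]
\end{Definition}

\begin{Theorem}\label{thm:transfer} Let $\lambda<\delta$ and $E\in V_\delta$, let $\pi:E^\om\to\lambda^\om$ be continuous, and suppose $A\subseteq\lambda^\om$ is $\delta$-invariant. Then $\pi^{-1}(A)$ is $\kappa$-homogeneous for every $\kappa<\delta$.
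\end{Theorem}

\begin{proof} The set $\lambda^\om\setminus A$ is also $\delta$-invariant, as we see by adding $\lambda$ to $p$. Since $\delta$ is a limit of Woodin cardinals, Theorem~\ref{thm:MS}(2) reduces us to proving the following for every $\delta$-invariant $A$: for arbitrarily large $\kappa<\delta$, the set $\pi^{-1}(A)$ is the projection of a $\kappa$-homogeneous subset of $(E\times\om)^\om$. Fix $p$ and $\Psi$ for $A$, and enlarge $\lambda$ so that it is infinite and $p\in\lambda^\om$.

Here is the plan. Given $y\in\lambda^\om$, we build a countable elementary submodel $X$, continuously in $y$. Each $y(n)$ will have the form $f_n(X\cap V_{\alpha_n})$ with $f_n\in X$, although $y(n)$ need not belong to $X$. Moreover $X$ will capture a condition $a_n$ that decides the ordinal represented by $f_n$ in the generic ultrapower. In $M$ the role of $X$ is played by a pointwise image of a rank of $V$. There the captured conditions lie in $G$, so the sequence being described can be read off from the pairs $(f_n,a_n)$ without further reference to $G$. Invariance then lets us build a tree that recognizes descriptions of members of $A$. Finally we show that the measures needed to find a branch through this tree already belong to $X$.

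Let $\F$ be the set of functions $f:\Pc(V_\alpha)\to\lambda$ with $\alpha<\delta$. For such an $f$ and a countable set $\sigma$, write $f[\sigma]=f(\sigma\cap V_\alpha)$. Let $D_f$ be the dense set of conditions that decide the ordinal $j(f)(j[V_\alpha])$. A \emph{label} is a pair $(f,a)$ with $a\in D_f$, and $\val(f,a)$ is the ordinal so decided. Since $|\F|=\delta$ and $\W$ contains the clubs, we can fix an inaccessible $\beta<\delta$ such that
\begin{itemize}
\item $\lambda<\beta$, and $\beta$ is a limit of measurable cardinals;
\item $D_f\cap V_\beta$ is semiproper at $\beta$ for every $f\in\F\cap V_\beta$.
\end{itemize}

A \emph{description} is a sequence $e\in(V_\beta)^\om$ in which each even term $e(2n)=(f_n,a_n)$ is a label. We associate with it two sequences of ordinals,
\[
\out(e)=\la f_n[\ran e]\ra_{n\in\om},\qquad \val(e)=\la\val(f_n,a_n)\ra_{n\in\om}.
\]
The description is \emph{honest} if $\out(e)^0=p$ and $\ran e\cap\bigcup a_n\in a_n$ for all $n$. In that case we say that it \emph{describes} $y_e=\out(e)^1\in\lambda^\om$. In a generic extension, the notions of label, description and $\val$ refer to the ground model objects. Statements made in $M$ refer to their images under $j$.

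\begin{Lemma}\label{lem:key} Suppose $g\in V[G]$ is small, $e\in V[g]$ is an $\om$-sequence with range $V_\beta$, and $j\circ e$ is an honest description in $M$. Then $e$ is a description, and
\[
y_{j\circ e}\in j(A)\iff V[g]\models\Psi(\val(e)^0,\val(e)^1).
\]
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}] By elementarity, each $e(2n)=(f_n,a_n)$ is a label. The range of $j\circ e$ is $j[V_\beta]$, so honesty gives $j[\bigcup a_n]\in j(a_n)$; that is, $a_n\in G$. If $f_n$ has domain $\Pc(V_\alpha)$, it follows that
\[
j(f_n)\bigl[j[V_\beta]\bigr]=j(f_n)(j[V_\alpha])=\val(f_n,a_n).
\]
Thus $\out(j\circ e)=\val(e)$. In particular $j(p)=\val(e)^0$ and $y_{j\circ e}=\val(e)^1$. Both sequences lie in $V[g]$, and Definition~\ref{def:inv} applies.
\end{proof}

\begin{Lemma}\label{lem:tree} There is a tree $T$ on $V_\beta\times V_\delta$ with the following properties.
\begin{enumerate}
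\item If $e$ is an honest description in the projection of $T$, then $y_e\in A$.
\item Suppose $e\in V[G]$ has range $V_\beta$, and in $M$ the sequence $j\circ e$ is an honest description of a member of $j(A)$. Then in $V[G]$ there is a branch $(e,w)$ through $T$ with $w\in(V_\eta)^\om$ for some $\eta<\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tree}] A \emph{certificate} is a triple $t=(P,q,\dot e)\in V_\delta$, where $P$ is a poset, and $q\in P$ forces that $\dot e$ is a description with range $\check V_\beta$ and that $\Psi(\val(\dot e)^0,\val(\dot e)^1)$ holds. Fix a limit ordinal $\eta_t<\delta$ with $t,V_\beta\in V_{\eta_t}$. Say that a countable $Y\subseteq V_{\eta_t}$ \emph{supports} $e\in(V_\beta)^\om$ if there is a descending sequence $\la q_n\ra$ of conditions in $Y$ below $q$ such that
\begin{itemize}
\item each dense open subset of $P$ that belongs to $Y$ contains some $q_n$;
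\item $q_n$ forces that the $n$th term of $\dot e$ is $e(n)$, for all $n$.
\end{itemize}

\begin{Claim}\label{claim:sound} There is a function $h_t:V_{\eta_t}^{<\om}\to V_{\eta_t}$ such that whenever a countable set closed under $h_t$ supports an honest description $e$, we have $y_e\in A$.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{claim:sound}] Otherwise the set $b$ of countable $Y$ that support an honest description of a sequence outside $A$ is stationary, and so is a condition in $\Q$. Take $G$ containing $b$. In $M$, the set $j[V_{\eta_t}]$ supports an honest description $e'$ with $y_{e'}\notin j(A)$. The witnessing conditions have the form $j(q_n)$, where the $q_n$ descend below $q$ and meet every dense open subset of $P$ in $V$. They generate a small generic $g$ containing $q$.

Let $e=\dot e^g$. For each $n$, some $q_m$ with $m\geq n$ forces that the $n$th term of $\dot e$ is $e(n)$. Applying $j$ and comparing with $j(q_n)$, we get $e'(n)=j(e(n))$. So $e'=j\circ e$. Since $t$ is a certificate, Lemma~\ref{lem:key} gives $y_{e'}\in j(A)$, a contradiction.
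\end{proof}

Let $T_t$ be the tree on $V_\beta\times V_{\eta_t}$ of attempts to build $e$, together with an enumeration of a set $Y$ closed under $h_t$ and a sequence $\la q_n\ra$ witnessing that $Y$ supports $e$. The closure of $Y$, the membership of each $q_n$ in $Y$, and the meeting of dense sets amount to countably many requirements, each asking for a suitable index. We have a branch supply these indices too. Then both in $V$ and in $V[G]$, the projection of $T_t$ is the set of $e$ supported by a countable set closed under $h_t$.

Let $T$ be the disjoint union of the trees $T_t$, formed by tagging every second coordinate with $t$. Claim~\ref{claim:sound} gives (1).

For (2), use Lemma~\ref{lem:small} to find a small $g\subseteq P$ with $e\in V[g]$, and choose a name $\dot e\in V_\delta$ for $e$. By Lemma~\ref{lem:key}, some $q\in g$ makes $t=(P,q,\dot e)$ a certificate. In $V[G]$ the set $V_{\eta_t}$ is countable and closed under $h_t$, and it supports $e$ by a sequence of conditions from $g$. So $e$ is in the projection of $T_t$.
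\end{proof}

As $\delta$ is Woodin, there are arbitrarily large $\kappa<\delta$ that are ${<}\delta$-strong for $T$. This means that for each $\eta<\delta$ there is an elementary $i:V\to N$ with critical point $\kappa$, such that $i(\kappa)>\eta$, $V_\eta\subseteq N$, and $i(T)\cap V_\eta=T\cap V_\eta$. Fix such a $\kappa>\beta$. A \emph{witness for $e$} is a wellfounded tower $\la\nu_n\ra$ of $\kappa$-complete measures on the powers of $V_\kappa$ such that $T_{e\rst n}\cap(V_\kappa)^n\in\nu_n$ for all $n$. If $e$ has a witness, then $e$ is in the projection of $T$.

\begin{Lemma}\label{lem:measures} There is a function $h:V_{\kappa+2}^{<\om}\to V_{\kappa+2}$ with the following property. If $Z$ is countable and closed under $h$, and $e$ is an honest description with $\ran e=Z\cap V_\beta$ and $y_e\in A$, then $e$ has a witness all of whose measures belong to $Z$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:measures}] Otherwise the sets $Z$ for which the conclusion fails form a condition in $\Q$. Take $G$ containing it. Then in $M$ there is an honest description $e'$ of a member of $j(A)$, with range $j[V_\beta]$, that has no witness drawn from $j[V_{\kappa+2}]$. Write $e'=j\circ e$. By Lemma~\ref{lem:tree}(2), there is a branch $(e,w)$ through $T$ with $w\in(V_\eta)^\om$, for some limit $\eta$ between $\kappa$ and $\delta$.

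In $V$, choose $i:V\to N$ as above for this $\eta$. For $u\in(V_\eta)^n$, put
\[
\nu(u)=\{X\subseteq(V_\kappa)^n\mid u\in i(X)\}.
\]
This is a $\kappa$-complete measure, and it belongs to $V_{\kappa+2}$. The function $\nu$ has two properties in $V$.
\begin{enumerate}[(a)]
\item If $(s,u)\in T$ and $u\in(V_\eta)^n$, then $T_s\cap(V_\kappa)^n\in\nu(u)$. Indeed $i(s)=s$, and $(s,u)\in i(T)$.
\item For every $v\in(V_\eta)^\om$, the tower $\la\nu(v\rst n)\ra$ is wellfounded. Given $X_n\in\nu(v\rst n)$, let $U$ be the tree of finite sequences whose initial segments lie in the respective $X_n$. Then $v$ is a branch through $i(U)$. So $i(U)$ is illfounded in $N$ by absoluteness, and $U$ is illfounded by elementarity.
\end{enumerate}
The function $j(\nu)$ has the corresponding properties in $M$. The sequence $j\circ w$ belongs to $M$, and $(e',j\circ w)$ is a branch through $j(T)$. Hence the measures
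\[
j(\nu)\bigl((j\circ w)\rst n\bigr)=j\bigl(\nu(w\rst n)\bigr)
\]
form a witness for $e'$ in $M$. They all lie in $j[V_{\kappa+2}]$, a contradiction.
\end{proof}

It remains to produce descriptions continuously. Call $X$ \emph{suitable} if it is a countable elementary submodel of $H_\theta$ that contains $\lambda,\beta,\kappa,h$ and the function $f\mapsto D_f$. The next lemma adds one label. It reads an ordinal off a supremum by means of a stationary partition, a device that goes back to Solovay.

\begin{Lemma}\label{lem:step} Let $X$ be suitable, $\alpha\in X\cap\beta$, and $\xi<\lambda$. There are a suitable $X'\supseteq X$ and a label $(f,a)\in X'\cap V_\beta$ such that
\[
X'\cap V_\alpha=X\cap V_\alpha,\qquad f[X']=\xi,\qquad X'\cap\textstyle\bigcup a\in a.
\]
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}] Choose a measurable $\rho\in X$ with $\alpha,\lambda<\rho<\beta$. In $X$, fix a normal measure $U$ on $\rho$, and a partition $\la S_\zeta\mid\zeta<\lambda\ra$ of the ordinals below $\rho$ of cofinality $\om$ into stationary sets. Define $f$ on $\Pc(V_\rho)$ by $f(\sigma)=\zeta$ if $\sup(\sigma\cap\rho)\in S_\zeta$, and $f(\sigma)=0$ if there is no such $\zeta$. Then $f\in X\cap\F\cap V_\beta$.

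If $Y\supseteq X$ is suitable and $\gamma\in\bigcap(U\cap Y)$, then
\[
Y(\gamma)=\{F(\gamma)\mid F\in Y\text{ is a function on }\rho\}
\]
is a suitable extension of $Y$ containing $\gamma$. Every function from $\rho$ to $V_\alpha$ is constant on a set in $U$, so $Y(\gamma)\cap V_\alpha=Y\cap V_\alpha$. The ordinal $\gamma$ can be taken arbitrarily large below $\rho$.

Since $S_\xi$ is a stationary set of ordinals of cofinality $\om$, there is a countable $W\prec H_\chi$, for a large regular $\chi$, with $H_\theta,X,U,\alpha\in W$ and $\sup(W\cap\rho)\in S_\xi$. By the previous paragraph we can build a chain $X=Y_0\subseteq Y_1\subseteq\cdots$ of suitable models, each belonging to $W$, such that $Y_n\cap V_\alpha=X\cap V_\alpha$ and $\bigcup_nY_n\cap\rho$ is cofinal in $W\cap\rho$. The union $Y$ is a subset of $W$, so $f[Y]=\xi$.

Finally, $D_f\cap V_\beta$ belongs to $Y$ and is semiproper at $\beta$. Extend $Y$ to a model $X'$ that captures it, with $X'\cap V_\rho=Y\cap V_\rho$. Let $a$ be the captured condition.
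\end{proof}

By recursion on $s\in\lambda^{<\om}$, choose suitable models $X_s$, ordinals $\alpha_s\in X_s\cap\beta$, and, for nonempty $s$, labels $\ell_s$. The choices of $X_\emptyset$ and $\alpha_\emptyset$ are arbitrary. For $s'=s^\frown\la\xi\ra$, obtain $X_{s'}$ and $\ell_{s'}$ by applying Lemma~\ref{lem:step} to $X_s$, $\alpha_s$ and $\xi$. Then choose $\alpha_{s'}\in X_{s'}\cap\beta$ above $\alpha_s$ and above the rank of $\ell_{s'}$. Fix enumerations of all the sets $X_s\cap V_\beta$.

For $z\in\lambda^\om$, let $X_z=\bigcup_nX_{z\rst n}$. Define $e_z$ by $e_z(2n)=\ell_{z\rst(n+1)}$, with the odd terms listing $X_z\cap V_\beta$ by dovetailing the fixed enumerations. Each term of $e_z$ depends on finitely many terms of $z$. For every $n$ we have
\[
X_z\cap V_{\alpha_{z\rst n}}=X_{z\rst n}\cap V_{\alpha_{z\rst n}},
\]
so the conclusions of Lemma~\ref{lem:step} about each label remain true of $X_z$. Thus $e_z$ is a description with range $X_z\cap V_\beta$ and $\out(e_z)=z$, and it is honest if $z^0=p$.

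Given $x\in E^\om$, let $z$ be the sequence with $z^0=p$ and $z^1=\pi(x)$. The set $X_z\cap V_{\kappa+2}$ is closed under $h$. So Lemmas~\ref{lem:tree}(1) and~\ref{lem:measures} give
\[
\pi(x)\in A\iff e_z\text{ has a witness all of whose measures belong to }X_z.
\]
By dovetailing again, list the $\kappa$-complete measures in $X_z$ on finite powers of $V_\kappa$ as $\la\nu^z_m\ra_{m\in\om}$, with each term depending on finitely many terms of $z$. Let $R$ be the set of $(x,r)\in E^\om\times\om^\om$ such that $\la\nu^z_{r(n)}\ra_{n\geq1}$ is a witness for $e_z$. By Lemma~\ref{lem:pad}, $R$ is $\kappa$-homogeneous, and its projection is $\pi^{-1}(A)$. This proves Theorem~\ref{thm:transfer}.
\end{proof}

\section{Determinacy for Chang sets}

We now verify invariance. For sets in $\Ch$ this rests on Woodin's observation that $V[G]$ has the same $\om$-sequences of ordinals as a Levy collapse of $V$ \cite[\S3.1]{La}. To handle the club filters we need a refinement. Whenever we speak of generics over $V[G]$, we work in a collapse extension large enough to contain them.

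Let $g$ be small. A $V[g]$-generic $K\subseteq\Coll(\om,{<}\delta)$ is \emph{adapted} if $V[g][K]$ and $V[G]$ have the same $\om$-sequences of ordinals. In that case each $K\rst\eta$, for $\eta<\delta$, belongs to $V[G]$, and $g\times K\rst\eta$ is small.

\begin{Lemma}\label{lem:levy} Let $g$ be small, let $\eta<\delta$, and let $k\in V[G]$ be $V[g]$-generic for $\Coll(\om,{<}\eta)$.
\begin{enumerate}
\item $k$ extends to an adapted $K$.
\item For every sufficiently large $\beta<\delta$ that is inaccessible in $V$ and a limit point of $\Gamma$, we can choose $K$ so that
\[
\bigcup_{\xi<\beta}V[g][K\rst\xi]=\bigcup_{\gamma\in\Gamma\cap\beta}V[G_\gamma].
\]
\end{enumerate}
\end{Lemma}

\begin{proof} We first make a single extension. Suppose $\gamma\in\Gamma$, $\eta<\gamma$, and $g,k\in V[G_\gamma]$. Let $\gamma'$ be the next member of $\Gamma$, and let $\rho=(2^\gamma)^V$. By the intermediate model theorem, $V[G_\gamma]$ is a generic extension of $V[g][k]$ by a poset $P$ of size at most $\rho$. In $V[g][k]$, the collapse $\Coll(\om,[\eta,\rho])$ is forcing equivalent to $P\times\Coll(\om,\rho)$. Now $\gamma'$ is inaccessible in $V[G_\gamma]$ and is $\om_1$ in $V[G_{\gamma'}]$, so the latter model contains a $V[G_\gamma]$-generic filter for $\Coll(\om,\rho)$. Hence $k$ extends to a $V[g]$-generic $k'\in V[G_{\gamma'}]$ on $\Coll(\om,{<}\rho+1)$ with $G_\gamma\in V[g][k']$.

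For (1), force over $V[G]$ with the poset of all $V[g]$-generic filters in $V[G]$ on proper initial segments of $\Coll(\om,{<}\delta)$ that extend $k$, ordered by extension. Let $K$ be the union of the generic. By the $\delta$-chain condition, $K$ is $V[g]$-generic, and each $\om$-sequence of ordinals in $V[g][K]$ lies in some $V[g][K\rst\xi]\subseteq V[G]$. Conversely, by density, $V[g][K]$ contains every $G_\gamma$ with $\gamma\in\Gamma$. By Lemma~\ref{lem:small}, $K$ is adapted.

For (2), suppose $g,k\in V[G_\gamma]$ for some $\gamma\in\Gamma$ with $\eta<\gamma<\beta$. As $\beta$ is countable in $V[G]$, we can repeat the single extension $\om$ times in $V[G]$, along a sequence from $\Gamma$ cofinal in $\beta$. Since $\beta$ is inaccessible in $V[g]$, the $\beta$-chain condition shows that the union is $V[g]$-generic for $\Coll(\om,{<}\beta)$. It satisfies the displayed equation. Now apply (1) to it.
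\end{proof}

\begin{Theorem}\label{thm:inv} Let $\lambda$ be infinite, and let $\A_\zeta=\A_\zeta(\lambda,\mu_\lambda)$. Suppose that every subset of $\Pc(\lambda^\om)$ belonging to $\A_\zeta$ is either club or nonstationary. Then each $A\subseteq\lambda^\om$ in $L(\A_\zeta)$ is $\delta$-invariant, for all sufficiently large Woodin limits $\delta$ of Woodin cardinals.
\end{Theorem}

\begin{proof} Fix a definition of $A$ over some $L_\vartheta(\A_\zeta)$, as in \S\ref{sec:chang}. Let $p\in\ON^\om$ list $\lambda,\zeta,\vartheta$, the number of the defining formula, and its parameters. Take $\delta$ with $p\in V_\delta$.

We define a substitute for the club filter in Levy collapses. For each infinite $\lambda^*<\delta^+$, fix in $V$ a surjection $w:\delta\to\lambda^*$. If $g$ is generic for a poset in $V_\delta$, and $K\subseteq\Coll(\om,{<}\delta)$ is $V[g]$-generic, put
\[
\tau^K_\beta=\bigcup_{\xi<\beta}\bigl(w[\xi]^\om\cap V[g][K\rst\xi]\bigr)\qquad(\beta<\delta).
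\]
Let $\mu^K$ be the family of $Z\subseteq\Pc((\lambda^*)^\om)$ in $V[g][K]$ such that $\{\beta\mid\tau^K_\beta\in Z\}$ includes a member of $\W$. The usual automorphisms witnessing the weak homogeneity of the collapse change none of the models $V[g][K\rst\xi]$. So they fix each $\tau^K_\beta$ and fix $\mu^K$.

Now fix $G$ and a small $g$, and take $\lambda^*=j(\lambda)$.

\begin{Claim}\label{claim:club} For every adapted $K$ and every $\xi\leq j(\zeta)$,
\[
\A_\xi(\lambda^*,\mu^K)=\A_\xi(\lambda^*,j(\mu_\lambda)).
\]
\end{Claim}

\begin{proof}[Proof of Claim~\ref{claim:club}] We use induction on $\xi$, for all adapted $K$ at once. The models $M$ and $V[g][K]$ have the same $\om$-sequences of ordinals, so by the inductive hypothesis the two structures have the same universe. Let $Z\subseteq\Pc((\lambda^*)^\om)$ belong to it. By elementarity, $Z$ is club or nonstationary in $M$. We must show that $Z\in\mu^K$ exactly in the first case.

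Fix a code for $Z$, and choose $\eta<\delta$ so that the code lies in $V[g][K\rst\eta]$. By the inductive hypothesis, the code denotes $Z$ relative to $\mu^{K'}$ for every adapted $K'$. By homogeneity of the collapse above $\eta$, there is therefore a set $S\in V[g][K\rst\eta]$ such that
\begin{equation}\label{eq:S}
S=\{\beta<\delta\mid\tau^{K'}_\beta\in Z\}\quad\text{for every adapted $K'$ extending $K\rst\eta$.}
\end{equation}
In $V[G]$, for limit points $\beta<\delta$ of $\Gamma$, put
\[
\tau_\beta=\bigcup_{\gamma\in\Gamma\cap\beta}\bigl(w[\gamma]^\om\cap V[G_\gamma]\bigr).
\]
These sets are countable, and so belong to $M$. They form a continuous increasing chain, whose union is $(\lambda^*)^\om$ by Lemma~\ref{lem:small}. If $\beta$ is also inaccessible in $V$ and sufficiently large, Lemma~\ref{lem:levy}(2) gives an adapted $K'$ extending $K\rst\eta$ with $\tau^{K'}_\beta=\tau_\beta$. For such $\beta$, \eqref{eq:S} shows that $\tau_\beta\in Z$ iff $\beta\in S$.

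Suppose $Z$ is club in $M$. Then $\tau_\beta\in Z$ for a club of $\beta$ in $V[G]$. So the set of $V$-inaccessible $\beta<\delta$ outside $S$ is nonstationary in $V[G]$. This set lies in $V[g][K\rst\eta]$, so by Lemma~\ref{lem:stat} it misses some $R(\vec D)$. As $R(\vec D)$ consists of inaccessibles, $R(\vec D)\subseteq S$. By \eqref{eq:S} with $K'=K$, we get $Z\in\mu^K$. If instead $Z$ is nonstationary in $M$, the same argument shows that $S$ misses a member of $\W$. Since $\W$ is a proper filter, $Z\notin\mu^K$.
\end{proof}

Let $\Psi(v,y)$ say: ``$\Coll(\om,{<}\delta)$ forces that $y$ belongs to the set defined by the data listed in $v$, when $\mu^{\dot K}$ is used in place of the club filter.'' Its parameters are $\delta$, $\W$, and the chosen surjections. Suppose $j(p),y\in V[g]$, and take an adapted $K$ by Lemma~\ref{lem:levy}(1). By the Claim, the set defined in $V[g][K]$ by the data in $j(p)$ is exactly $j(A)$. By homogeneity, $y\in j(A)$ iff $V[g]\models\Psi(j(p),y)$.
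\end{proof}

\begin{Theorem}\label{thm:main} Assume there is a proper class of Woodin limits of Woodin cardinals. Then every Chang set $B\subseteq E^\om$ is $\kappa$-homogeneous for all $\kappa$, and $G(B)$ is determined. In particular, for every ordinal $\lambda$, every game on $\lambda$ with payoff set in $\Ch^+$ is determined.
\end{Theorem}

\begin{proof} Fix an infinite $\lambda$. We show by induction that the hypothesis of Theorem~\ref{thm:inv} holds for all $\zeta$. It is trivial for $\zeta=0$, and it passes to limits. Suppose it holds for $\zeta$, and let $Z\subseteq\Pc(\lambda^\om)$ belong to $\A_{\zeta+1}$.

Consider the game with moves in $\lambda^\om$ in which I wins if the set of all moves made is in $Z$. Flattening a sequence of sequences into one sequence is continuous, so the payoff set is a continuous preimage of a subset of $\lambda^\om$ that lies in $L(\A_\zeta)$. By Theorems~\ref{thm:inv}, \ref{thm:transfer} and~\ref{thm:MS}(1), the game is determined. If a nonempty countable $\tau$ is closed under a winning strategy, the other player can enumerate $\tau$, and then $\tau$ is the set of all moves made. So $Z$ is club if I wins, and nonstationary if II wins. This completes the induction.

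Every set of $\om$-sequences of ordinals in $\Ch^+$ is a subset of $\lambda^\om$ belonging to some $\A_\zeta(\lambda,\mu_\lambda)$, for large enough $\lambda$. By Theorem~\ref{thm:inv}, it is $\delta$-invariant for arbitrarily large $\delta$. Theorems~\ref{thm:transfer} and~\ref{thm:MS}(1) finish the proof.
\end{proof}

Along the way we have reproved two of Woodin's results: $\Ch^+\models\AD$, and each $\mu_\lambda$ is an ultrafilter on the sets of $\Ch^+$.

\section{Determinacy results in class theories}\label{sec:class}

We turn to the setting of \cite{GH,Ha}, in which the moves range over $\ON$ and strategies are classes. A \emph{Chang class game} is given by a formula $\varphi$ and a continuous class function $\pi:\ON^\om\to\ON^\om$, the latter coded by a class function on finite sequences. Player I wins the play $x$ if $\Ch^+\models\varphi(\pi(x))$. Any parameter from $\Ch^+$ can be absorbed into $\pi$, as can any class of rules. These games include the Borel class games. They also include every game whose winning condition is first-order definable over the Chang model.

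By \emph{$\Pi^1_1$ reflection} we mean the following scheme, a fragment of Bernays's reflection principle \cite{Be}: if a $\Pi^1_1$ formula holds of a class $A$, then it holds of $A\cap V_\kappa$ in $(V_\kappa,{\in},V_{\kappa+1})$, for some inaccessible $\kappa$.

\begin{Theorem}\label{thm:class} Assume there is a proper class of Woodin limits of Woodin cardinals.
\begin{enumerate}
\item For every inaccessible $\kappa$, all Chang class games are determined in the model $(V_\kappa,{\in},V_{\kappa+1})$ of $\MK$.
\item In $\NBG$ with $\Pi^1_1$ reflection, all Chang class games are determined.
\end{enumerate}
\end{Theorem}

\begin{proof} For (1), note that $V_\kappa$ computes $\A_\zeta(\lambda,\mu_\lambda)$ correctly for $\lambda,\zeta<\kappa$. The filters $\mu_\lambda$ are uniformly recoverable from $\mu_\kappa$, so the set $(\Ch^+)^{V_\kappa}$ is an element of $L(\kappa^\om)[\mu_\kappa]$. Hence so is
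\[
\{y\in\kappa^\om\mid(\Ch^+)^{V_\kappa}\models\varphi(y)\}.
\]
A Chang class game of $(V_\kappa,{\in},V_{\kappa+1})$ is thus a game on $\kappa$ whose payoff is a Chang set. The strategy given by Theorem~\ref{thm:main} is a class of the model.

For (2), plays are sets, so it is a first-order matter whether a given class is a winning strategy. The assertion that $\pi$ codes a continuous function and that neither player has a winning strategy is therefore $\Pi^1_1$. If true, it reflects to an inaccessible $\kappa$, contradicting (1).
\end{proof}

\begin{Remark} Some assumption about classes is needed in (2). The argument of \cite[\S5]{Ha} relativizes to a predicate coding $V_\kappa$. For any inaccessible $\kappa$, it gives a model of $\MK$ with first-order part $V_\kappa$ in which a $\Sigma^0_4$ class game is not determined. So no first-order large cardinal axiom true in such a $V_\kappa$ suffices over $\MK$, even for Borel class games.
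\end{Remark}

\section{On consequences and limits of ordinal determinacy}

In this section we assume a proper class of Woodin limits of Woodin cardinals. Although $\Ch^+$ need not contain the winning strategies, it can tell who wins.

\begin{Corollary}\label{cor:long} Let $\lambda$ be infinite. If $B\subseteq\lambda^\om\times\lambda^\om$ is in $\Ch^+$, then so is $\{x\mid\text{\textup{I} wins }G(B_x)\}$. Consequently, for each $n\geq1$, every game on $\lambda$ of length $\om\cdot n$ with payoff set in $\Ch^+$ is determined.
\end{Corollary}

\begin{proof} If a countable $\tau\subseteq\lambda$ is closed under a winning strategy in $G(B_x)$, then that strategy also wins the game with moves restricted to $\tau$. Since $G(B_x)$ is determined, I wins it iff I wins the restricted game for club many $\tau$. Strategies for the restricted games are coded by $\om$-sequences of ordinals, so this condition can be evaluated in $\Ch^+$.

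For the second statement use induction on $n$. The set of positions of length $\om\cdot n$ from which I wins the last block of a game of length $\om\cdot(n+1)$ is in $\Ch^+$. The winner of the shorter game with this payoff set wins the longer game, by continuing with a winning strategy for the last block.
\end{proof}

Perfect set theorems at a singular cardinal $\lambda$ have been derived from large cardinals at or below $\lambda$, for various classes of definable sets \cite{LM,DIL}. For sets in $\Ch^+$, large cardinals above $\lambda$ are enough. The following applies to $\aleph_\om$ whenever that cardinal is a strong limit.

\begin{Corollary} Let $\lambda$ be a strong limit cardinal, and the supremum of an increasing sequence $\la\lambda_n\ra_{n\in\om}$ of infinite cardinals. If $A\subseteq\lambda^\om$ is in $\Ch^+$, then either $|A|\leq\lambda$, or $A$ includes a closed set homeomorphic to $\prod_n\lambda_n$.
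\end{Corollary}

\begin{proof} We use a version of Davis's perfect set game. Call a subset of $\lambda^{<\om}$ \emph{bounded} if it is included in $\alpha^{<\om}$ for some $\alpha<\lambda$. Let $s_0=\emptyset$. In round $n$, Player I plays a bounded set of $\lambda_n$ proper extensions of $s_n$, all of the same length, and II chooses one of them as $s_{n+1}$. Player I wins if $\bigcup_ns_n\in A$. The payoff is a Chang set, so the game is determined. If I wins, the outcomes of a winning strategy form the required closed set.

Suppose II has a winning strategy. Let $q$ be a position consistent with it at the start of round $n$. Let $A_q$ be the set of $x\supseteq s_n$ such that no move of I at $q$ leads the strategy to choose an initial segment of $x$. Every $x\in A$ belongs to some $A_q$, since otherwise I could steer the play to $x$.

For $m>|s_n|$, the set $\{x\rst m\mid x\in A_q\}$ has size at most $\lambda_n$. For otherwise, being a countable union of bounded sets, it would include a legal move, to which the strategy must reply. Hence $|A_q|\leq\lambda_n^\om<\lambda$. There are only $\lambda$ positions, so $|A|\leq\lambda$.
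\end{proof}

\begin{Remark}\label{rem:limits} In a Chang set, arbitrary parameters enter only through the continuous map $\pi$. This restriction is necessary. Let $S\subseteq\om_1$ be stationary and costationary, and let $B=\{x\in\om_1^\om\mid\sup x\in S\}$. Any strategy has limit closure points both in $S$ and outside $S$, and the opponent can play cofinally in any of them. So $G(B)$ is not determined. Yet $B$ is the projection of a closed subset of $\om_1^\om\times\om_1^\om$, in which the second coordinate guesses the supremum and verifies it.

Nor can large cardinals extend Theorem~\ref{thm:main} to all payoff sets definable in $V$. Countably closed set forcing can code $S$ into the continuum function, while preserving our hypothesis and the stationarity of $S$ and its complement.
\end{Remark}

We have not determined the exact consistency strength of the conclusion of Theorem~\ref{thm:main}. We also do not know whether it is consistent that every game on ordinals with ordinal definable payoff is determined, as envisaged in \cite{Ta}. Finally, the induction in Corollary~\ref{cor:long} stops short of length $\om^2$. Neeman's results for integer moves \cite{Ne} suggest that this is a limitation of the method.

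\begin{Conjecture} If there is a proper class of Woodin limits of Woodin cardinals, then every game on an ordinal, of fixed countable length and with payoff set in $\Ch^+$, is determined.
\end{Conjecture}

\begin{thebibliography}{99}

\bibitem{Be} P. Bernays, \emph{Zur Frage der Unendlichkeitsschemata in der axiomatischen Mengenlehre}, Essays on the Foundations of Mathematics, Magnes Press, 1961, 3--49.

\bibitem{DIL} V. Dimonte, M. Iannella and P. L\"ucke, \emph{Descriptive properties of I2-embeddings}, arXiv:2311.00376.

\bibitem{Fr} H. Friedman, \emph{Higher set theory and mathematical practice}, Ann. Math. Logic \textbf{2} (1971), 325--357.

\bibitem{GS} T. Gappo and G. Sargsyan, \emph{Determinacy in the Chang model}, arXiv:2302.06487.

\bibitem{GH} V. Gitman and J. D. Hamkins, \emph{Open determinacy for class games}, arXiv:1509.01099.

\bibitem{Ha} S. Hachtman, \emph{Determinacy separations for class games}, arXiv preprint, July 2016.

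\bibitem{HK} L. A. Harrington and A. S. Kechris, \emph{On the determinacy of games on ordinals}, Ann. Math. Logic \textbf{20} (1981), 109--154.

\bibitem{La} P. B. Larson, \emph{The Stationary Tower: Notes on a Course by W. Hugh Woodin}, University Lecture Series 32, Amer. Math. Soc., 2004.

\bibitem{LM} P. L\"ucke and S. M\"uller, \emph{$\Sigma_1$-definability at higher cardinals: Thin sets, almost disjoint families and long well-orders}, arXiv:2110.01468.

\bibitem{Ma75} D. A. Martin, \emph{Borel determinacy}, Ann. of Math. \textbf{102} (1975), 363--371.

\bibitem{MaBook} D. A. Martin, \emph{Determinacy of Infinitely Long Games}, book draft, November 2020.

\bibitem{MS} D. A. Martin and J. R. Steel, \emph{A proof of projective determinacy}, J. Amer. Math. Soc. \textbf{2} (1989), 71--125.

\bibitem{My} J. Mycielski, \emph{On the axiom of determinateness}, Fund. Math. \textbf{53} (1964), 205--224.

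\bibitem{Ne} I. Neeman, \emph{The Determinacy of Long Games}, de Gruyter, 2004.

\bibitem{Sa} K. Sato, \emph{Elementary inductive dichotomy: Separation of open and clopen determinacies with infinite alternatives}, Ann. Pure Appl. Logic \textbf{171} (2020).

\bibitem{St} J. R. Steel, \emph{The derived model theorem}, Logic Colloquium 2006, Lecture Notes in Logic 32, 2009, 280--327.

\bibitem{Ta} D. Taranovsky, \emph{Determinacy maximum}, arXiv:math/0311095.

\bibitem{Wo} W. H. Woodin, \emph{Determinacy and generic absoluteness}, as reported in \cite{GS}.

\end{thebibliography}

\end{document}
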